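\documentclass[12pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\var}{\varepsilon}
\newcommand{\tx}{\widetilde x}
\newcommand{\oDe}{\overline\Delta}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Grauert tubes over complete manifolds are Stein}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every Grauert tube over a complete real analytic Riemannian manifold is Stein. No symmetry or bound on the geometry is assumed, and the radius may be maximal or infinite. The proof rests on an inequality for analytic discs, which also gives explicit bounds on holomorphic hulls and a Carleman approximation theorem.
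\end{abstract}

\section{Introduction}

When a real manifold is complexified by a canonical procedure, does the result carry many holomorphic functions? If we are free to shrink the complexification, the answer has been known since Grauert's work on the Levi problem \cite{G}: every real analytic manifold has arbitrarily thin Stein neighborhoods in its complexification. A Riemannian metric, however, singles out complexifications of a definite size and shape. This paper is about whether these are Stein as they stand.

Let $M$ be a connected, complete, real analytic Riemannian manifold and $p:TM\to M$ its tangent bundle. We identify $M$ with the zero section, and put $T^rM=\{v\in TM:|v|<r\}$ for $0<r\le\infty$. Any geodesic $x:\bR\to M$, of whatever speed, extends to a map
\[
\tx:\bC\ni\tau+it\mapsto t\dot x(\tau)\in TM.
\]

\begin{defn}
A complex structure on $T^rM$ is adapted if $\tx$ is holomorphic on $\tx^{-1}(T^rM)$ for every geodesic $x$. With such a structure $T^rM$ is called a Grauert tube.
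\end{defn}

These structures were introduced by Lempert--Sz\H{o}ke \cite{LSz} and Guillemin--Stenzel \cite{GS}. They are unique when they exist, and over a compact $M$ they exist for small $r$, see also \cite{Sz}. The energy
\[
E(v)=|v|^2/2
\]
is strictly plurisubharmonic, so that over a compact $M$ all Grauert tubes are Stein.

Over a noncompact $M$ the energy does not exhaust, and whether the tubes are Stein has been an open problem. Kan discusses it in \cite{K1}, where she records a positive answer for manifolds that cover compact ones and for homogeneous manifolds of nonnegative curvature. In \cite{K1,K2} she constructs Stein tubes over further special manifolds. For symmetric spaces of noncompact type Burns--Halverscheid--Hind \cite{BHH} proved that even the maximal domain of the adapted structure is Stein. That domain is in general not a tube, and Halverscheid--Iannuzzi \cite{HI} found that over generalized Heisenberg groups it need not be holomorphically convex or separable. More recent work on the function theory of tubes, such as Song's \cite{So}, assumes $M$ compact. We solve the problem in general.

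\begin{thm}
If $M$ is complete, then every Grauert tube $T^rM$, $0<r\le\infty$, is a Stein manifold.
\end{thm}

Completeness cannot be omitted, see Example 7.2. What has to be found is a plurisubharmonic function that tends to infinity in the direction of $M$. The obvious candidate is $\rho\circ p+CE$, with $\rho$ a smoothed distance function. This works if the Levi form of $\rho\circ p$ is bounded in terms of the Levi form of $E$. But it is not clear where such a bound would come from, since the existence of a tube does not even keep the curvature of $M$ bounded (Example 7.1). We will not estimate second derivatives of $\rho\circ p$ at all. Instead, we show that $\rho\circ p$ has the mean value property on analytic discs up to a bounded error.

Let $\Delta\subset\bC$ be the unit disc and $\sigma$ normalized arc length on $\partial\Delta$. By a disc in a complex manifold $Y$ we mean a continuous map $\varphi:\oDe\to Y$, holomorphic in $\Delta$. For a function $u$ on $Y$ we write
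\[
D_\varphi u=\int_{\partial\Delta}u\circ\varphi\,d\sigma-u(\varphi(0)).
\]

\begin{thm}
Let $T^rM$ be a Grauert tube over a complete $M$, and $0<s<r$. Then for any disc $\varphi$ in $T^sM$
\begin{equation}\label{main}
\int_{\partial\Delta}\dist\big(p\varphi(\zeta),p\varphi(0)\big)\,d\sigma(\zeta)\le\frac{2}{\cos(\pi s/2r)}\sqrt{D_\varphi E}.
\end{equation}
\end{thm}

Here and below $\pi s/2r=0$ if $r=\infty$. When $M=\bR$ and $TM=\bC$, the inequality follows from Parseval's formula for conjugate functions. In general the constant depends neither on $M$ nor on its dimension.

Our starting point is the mechanism behind Lempert's uniqueness theorem for adapted structures, \cite[Theorems 6.2, 7.3]{L2}, which goes back to \cite{LSz}. Variations of the maps $\tx$ are holomorphic vector fields along $\tx$. The coefficients that express some of these fields through others are therefore holomorphic, and are determined by their values at real parameters. In Section 2 we use this to continue the dual metric of $M$ to a holomorphic quadratic form $Q$ on the cotangent bundle of the whole tube, and to estimate $Q$ by the Schwarz lemma. In Section 3 we vary arbitrary discs rather than complexified geodesics. A disc that nearly minimizes $D_\varphi\Psi$ carries a holomorphic covector field that is close to $\partial\Psi$ on the boundary, and $Q$ turns this field into a holomorphic function. The mean value property of that function leads to Theorem 1.3 in Section 4. Section 5 derives Theorem 1.2. In Section 6 we show that continuous functions on $M$ can be approximated, in the sense of Carleman, by functions holomorphic on all of $T^rM$. The last section has examples.

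\section{Variation of complexified geodesics}

In this section $X=T^rM$ is a Grauert tube over a complete $M$ of dimension $n$. We view functions on $M$ as functions on $X$, by composing with $p$. We will use the known description of $X$ near the zero section \cite{LSz,Sz}: there the adapted structure is pulled back from a complexification of $M$, by the map that sends $\dot x(0)$ to the value at $i$ of the holomorphic continuation of the geodesic $x$. In particular, near $M$ the structure is real analytic, and $M\subset X$ is an analytic, maximally totally real submanifold.

Let $e=(e_1,\dots,e_n)$ be an orthonormal frame at a point of $M$, let $x$ be the geodesic with $\dot x(0)=e_1$, and $\cJ$ the space of Jacobi fields along $x$. If $J\in\cJ$ is the variation $\partial x_\lambda/\partial\lambda|_{\lambda=0}$ of a family of geodesics, put
\[
\widetilde J(z)=\frac{\partial\tx_\lambda(z)}{\partial\lambda}\Big|_{\lambda=0}\in T_{\tx(z)}X,\qquad|\im z|<r.
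\]
The horizontal and vertical components of $\widetilde J(\tau+it)$ are $J(\tau)$ and $tJ'(\tau)$, the prime denoting covariant derivative. As the maps $\tx_\lambda$ are holomorphic, the $(1,0)$ part $J^{10}$ of $\widetilde J$ is a holomorphic section of $\tx^*T^{10}X$. Define a basis $A_j,B_j$ of $\cJ$ by
\[
A_j(0)=B_j'(0)=e_j,\qquad A_j'(0)=B_j(0)=0,
\]
and let $\Sigma=\{z\in\bC:0<\im z<r\}$. Most of the following lemma is in \cite{LSz}; we include a proof for completeness.

\begin{lem}
If $z\in\Sigma$ or $z$ is near $0$, the vectors $A_j^{10}(z)$ form a basis of $T^{10}_{\tx(z)}X$. The holomorphic matrix function $f=f_e$ defined there by
\begin{equation}\label{deff}
B_k^{10}=\sum_jf_{jk}A_j^{10}
\end{equation}
has the following properties.

(a) $f$ is symmetric, its first column is $(z,0,\dots,0)^T$, and $\im f$ is positive definite on $\Sigma$.

(b) $f(0)=0$. For real $z$ near $0$ the matrix $f(z)$ is real, and $f'(z)$ is the inverse of the Gram matrix of $A_1(z),\dots,A_n(z)$.

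(c) $f_e(z)$ is a real analytic function of the frame $e$ and $z\in\Sigma$.
\end{lem}

\begin{proof}
Since $M$ is totally real, the $A_j^{10}(z)$ are independent near $0$, and for real $z$ near $0$ equation \eqref{deff} means $B_k=\sum_j f_{jk}A_j$. Writing the fields as columns of matrices in a parallel orthonormal frame, we have $B=Af$. The Wronskian identities $A^TA'=A'^TA$ and $A^TB'-A'^TB=I$ give $A^TAf'=I$, which proves (b). Also $B_1(\tau)=\tau A_1(\tau)$, which gives the first column of $f$.

Extend $J\mapsto J^{10}(z)$ to a complex linear map $\bC\otimes\cJ\to T^{10}_{\tx(z)}X$. This map is onto whenever $|\im z|<r$, so its kernel $K(z)$ is $n$ dimensional and varies holomorphically. For real $z$ the kernel consists of the fields that vanish at $z$, and is Lagrangian for the symplectic form $\omega(J,L)=\langle J,L'\rangle-\langle J',L\rangle$. Hence $K(z)$ is Lagrangian for all $z$. If $z\in\Sigma$, then $K(z)$ contains no nonzero real field, and therefore the Hermitian form $i\omega(J,\overline L)$ is nondegenerate on $K(z)$. Wherever the $A_j^{10}$ are independent, $K(z)$ consists of the fields $J=\sum_kc_k\big(B_k-\sum_jf_{jk}(z)A_j\big)$, $c\in\bC^n$. Thus $f$ is symmetric there, and
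\[
i\omega(J,\overline J)=2\,\overline c^{\,T}\big(\im f(z)\big)c.
\]
As $f(z)=zI+O(z^2)$, the Hermitian form is positive definite on $K(it)$ for small $t>0$, hence on $K(z)$ for all $z\in\Sigma$. But it vanishes on the complex span of the $A_j$, which therefore meets $K(z)$ in $0$ only. So the $A_j^{10}$ are independent on $\Sigma$, and (a) follows.

As to (c), $f_e(z)$ is continuous in $(e,z)$, and by the analyticity of the Jacobi equation it is analytic near any $(e^0,0)$. Since $\Sigma$ is connected, it suffices to show the following: if $f$ is analytic near $(e^0,z_0)$, and the disc $|z-z_0|\le R$ lies in $\Sigma$, then $f$ is analytic near $(e^0,z)$ whenever $|z-z_0|<R$. Expand $f_e(z)=\sum c_k(e)(z-z_0)^k$. The $c_k$ extend holomorphically to a fixed complex neighborhood of $e^0$, where $|c_k|\le C\delta^{-k}$ with some $\delta>0$. For real $e$ near $e^0$ we have $|c_k(e)|\le CR^{-k}$. Given $R'<R$, the two constants theorem, applied on complexified real lines, yields a smaller complex neighborhood of $e^0$ on which $|c_k|\le C(R')^{-k}$ for all $k$. This proves the claim.
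\end{proof}

By a holomorphic quadratic form on a complex manifold $Y$ we mean a holomorphic section $Q$ of the symmetric square of $T^{10}Y$. We write $Q(\alpha,\beta)$ for its value on $(1,0)$ covectors, and $Q(\alpha)=Q(\alpha,\alpha)$.

\begin{thm}
The energy $E$ is strictly plurisubharmonic on $X$. There is a holomorphic quadratic form $Q$ on $X$ such that for any smooth $\rho:M\to\bR$ and at any $v\in X$
\begin{gather}
Q(\partial E)=-2E,\qquad\re Q(\partial E,\partial\rho)=0,\label{Q1}\\
|Q(\partial\rho)|\le\frac{|d\rho(pv)|^2}{\cos^2(\pi|v|/2r)}.\label{Q2}
\end{gather}
\end{thm}

The first statement is from \cite{GS,LSz}. Near $M$ the first identity in \eqref{Q1} is the familiar complexified eikonal equation, and the continuation of the metric to tubes of infinite radius was studied by Aguilar--Burns \cite{AB}. What matters for us is that $Q$ has no poles, and that \eqref{Q2} is uniform.

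\begin{proof}
Let $v=te_1=\tx(it)$, $0<t<r$. With a covector $\alpha\in\bC\otimes T_v^*X$ associate $a,b\in\bC^n$,
\[
a_j=\alpha\big(\widetilde A_j(it)\big),\qquad b_j=\alpha\big(\widetilde B_j(it)\big).
\]
Here $\widetilde A_j(it)$ is the horizontal lift of $e_j$, and $\widetilde B_j(it)$ is the vertical lift of $te_j$. By \eqref{deff}, $\alpha$ is of type $(1,0)$ if and only if $b=f(it)a$. For such $\alpha$ set
\begin{equation}\label{defQ}
Q(\alpha)=4\,a^Tf'(it)\,a.
\end{equation}
This is independent of the choice of $e_2,\dots,e_n$. By Lemma 2.1(c) both the complex structure and $Q$ are real analytic on $X\setminus M$.

The dual metric of $M$ is an analytic quadratic form on $(1,0)$ covectors along $M$. It extends to a holomorphic quadratic form $Q_0$ on a neighborhood of $M$, which we take with star shaped fibers. The matrix of $Q_0$ along $\tx$ in the frame $A_j^{10}$ is holomorphic in $z$. By Lemma 2.1(b) it equals $f'(z)$ for real $z$ near $0$, hence also at $z=it$. Thus $Q=4Q_0$ near $M$. So $Q$ extends analytically across $M$, and $\overline\partial Q$, being real analytic and zero near $M$, vanishes on all of $X$.

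If $\alpha=\partial u$ with a real function $u$, then $2\re a_j=\widetilde A_ju$ and $2\re b_j=\widetilde B_ju$. Together with $b=f(it)a$ these equations determine $a$, because $\im f(it)$ is invertible. For $u=E$ they read $\re a=0$, $\re b=(t^2/2,0,\dots,0)^T$, and the solution is
\[
a=(-it/2,0,\dots,0)^T,\qquad b=(t^2/2,0,\dots,0)^T.
\]
Hence $-2\im\partial E$ is the canonical $1$--form $\langle v,p_*\,\cdot\,\rangle$ of $TM$, and $i\partial\overline\partial E=d\im\partial E$ is nondegenerate. It is positive along $M$, where $E$ is minimal, and therefore positive everywhere. Furthermore, by \eqref{defQ} and Lemma 2.1(a), $Q(\partial E)=-t^2$, and for an arbitrary $(1,0)$ covector $\alpha$ with components $a,b$
\[
Q(\partial E,\alpha)=-2it\,a_1=-2b_1.
\]
When $\alpha=\partial\rho$ we have $\re b=0$. This proves \eqref{Q1} off $M$, and by continuity on $M$.

It suffices to prove \eqref{Q2} for $v\neq0$ and $r<\infty$, since an infinite tube contains tubes of all finite radii. Put $c=\pi/2r$. For $\alpha=\partial\rho$ write $b=i\beta$, $\beta\in\bR^n$; we can assume $\beta\ne0$. The matrix $h=-f^{-1}$ is holomorphic on $\Sigma$ and has positive definite imaginary part. Keeping $\beta$ fixed, let
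\[
\eta(z)=\beta^Th(z)\beta,\qquad z\in\Sigma.
\]
From $a=-ih(it)\beta$ and $h'=f^{-1}f'f^{-1}$ we obtain
\begin{equation}\label{eta}
Q(\partial\rho)=-4\eta'(it),\qquad\im\eta(it)=\beta^T\re a\le|\beta|\,|d\rho|/2.
\end{equation}

By Lemma 2.1(b), $\eta(z)+|\beta|^2c\coth cz$ is holomorphic near $0$ and real at $0$. The function $\coth cz$ is real on $\partial\Sigma\setminus\{0\}$, and tends to $\pm1$ at the ends of $\Sigma$. As $\im\eta>0$, the imaginary part of $\eta(z)+|\beta|^2c\coth cz$ has nonnegative lower limit at each boundary point and each end of $\Sigma$. By the minimum principle it is nonnegative on $\Sigma$, so that
\[
\im\eta(it)\ge|\beta|^2c\cot ct.
\]
Together with \eqref{eta} this gives $\im\eta(it)\le|d\rho|^2(\tan ct)/4c$. Finally, $\eta$ maps $\Sigma$ into the upper half plane, and the Poincar\'e metric of $\Sigma$ has density $2c/\sin2ct$ at $it$. By the Schwarz--Pick lemma
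\[
|Q(\partial\rho)|=4|\eta'(it)|\le\frac{8c}{\sin2ct}\im\eta(it)\le\frac{|d\rho|^2}{\cos^2ct}.\qedhere
\]
\end{proof}

\section{Almost stationary discs}

This section deals with general complex manifolds $Y$. The envelope of an upper semicontinuous function $u:Y\to\bR$ is
\[
P_Yu(y)=\inf\Big\{\int_{\partial\Delta}u\circ\varphi\,d\sigma:\ \varphi\text{ is a disc in }Y,\ \varphi(0)=y\Big\}.
\]
Clearly $P_Yu\le u$, and $P_Yu\ge w$ for any plurisubharmonic $w\le u$. By a theorem of Poletsky \cite{P2}, extended to arbitrary manifolds by Rosay \cite{R}, $P_Yu$ is plurisubharmonic (possibly $\equiv-\infty$ on some components). Plurisubharmonic functions are not assumed continuous.

\begin{thm}
Let $Y$ be a connected complex manifold that admits a smooth strictly plurisubharmonic function, and $Q$ a holomorphic quadratic form on $Y$. Let $\Psi:Y\to\bR$ be smooth. Suppose there is a continuous plurisubharmonic function $w\le\Psi$ that agrees with $\Psi$ outside a compact set. Then the infimum $m$ of $D_\varphi\Psi$ over all discs in $Y$ is finite, and there are discs $\varphi_k$ in $Y$ such that
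\[
\lim_{k\to\infty}D_{\varphi_k}\Psi=m,\qquad\liminf_{k\to\infty}D_{\varphi_k}\re Q(\partial\Psi)\ge0.
\]
\end{thm}

If the infimum were attained at $\varphi$, then $\partial\Psi$ would extend from the boundary of $\varphi$ to a holomorphic covector field along $\varphi$. This is the type of stationarity that Lempert \cite{L1} and Poletsky \cite{P1} found for extremal discs. We have no reason to expect minimizers, and will make do with an approximate version.

We need a theorem of Forstneri\v c \cite[Theorem 1.2]{F}. It implies that the graph of any disc $\varphi$ has a neighborhood in $\bC\times Y$ that is biholomorphic to an open subset of $\bC\times\bC^n$, $n=\dim Y$, by a map that preserves the first coordinate. Writing the inverse map as $(\zeta,y)\mapsto(\zeta,\Gamma(\zeta,y))$, we have
\[
\varphi(\zeta)=\Gamma(\zeta,y(\zeta))
\]
with a disc $y$ in $\bC^n$. The derivative of $\Gamma$ in the second variable trivializes $\varphi^*T^{10}Y$ and its dual, continuously over $\oDe$ and holomorphically over $\Delta$. Hardy spaces of sections will refer to this trivialization. Norms, on the other hand, will refer to a fixed complete Hermitian metric on $Y$.

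\begin{lem}
In the situation of Theorem 3.1, $m$ is finite, and there are a compact $L\subset Y$ and a constant $C$ with the following property. For each $\var\in(0,1)$ there are a disc $\varphi$ with image in $L$ and a holomorphic $(1,0)$ covector field $\xi$ along $\varphi$, of Hardy class $H^1$, such that with $\alpha=(\partial\Psi)\circ\varphi$
\begin{equation}\label{stat}
D_\varphi\Psi\le m+\var^2,\qquad\xi(0)=\alpha(0),\qquad\int_{\partial\Delta}|\xi-\alpha|\,d\sigma\le C\var.
\end{equation}
\end{lem}

\begin{proof}
First we confine the discs. Let $w=\Psi$ outside the compact set $K$, and let $\Omega\supset K$ be open, nonempty, and relatively compact. On $\Omega$ we have $w\le P_\Omega\Psi\le\Psi$, so $P_\Omega\Psi=w$ on $\Omega\setminus K$. Extending $P_\Omega\Psi$ by $w$ we therefore obtain a plurisubharmonic function $u\le\Psi$ on $Y$, equal to $\Psi$ outside $K$. For any disc $\varphi$ in $Y$
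\[
D_\varphi\Psi\ge u(\varphi(0))-\Psi(\varphi(0))\ge\inf_\Omega(P_\Omega\Psi-\Psi)\ge\min_Y(w-\Psi).
\]
The third expression is the infimum of $D_\psi\Psi$ over discs $\psi$ in $\Omega$. So this infimum equals $m$, and $m$ is finite.

The discs in $Y$ form a complete metric space under the uniform distance $d$, and $D_\varphi\Psi$ is a continuous function on it. Choose a disc $\psi$ in $\Omega$ with $D_\psi\Psi\le m+\var^2$. Ekeland's variational principle \cite{E} provides a disc $\varphi$ such that $d(\varphi,\psi)\le\var$, $D_\varphi\Psi\le m+\var^2$, and
\begin{equation}\label{eke}
D_{\varphi'}\Psi\ge D_\varphi\Psi-\var\,d(\varphi,\varphi')\qquad\text{for all discs }\varphi'\text{ in }Y.
\end{equation}
The image of $\varphi$ lies in the closed $1$--neighborhood $L$ of $\Omega$, which is compact. The constants below will be independent of $\var$.

Let $V$ be a continuous section of $\varphi^*T^{10}Y$ over $\oDe$, holomorphic over $\Delta$, and put
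\[
\Lambda(V)=\int_{\partial\Delta}\alpha(V)\,d\sigma-\alpha(0)\big(V(0)\big).
\]
For small $\mu\in\bC$ the maps $\varphi_\mu(\zeta)=\Gamma\big(\zeta,y(\zeta)+\mu V(\zeta)\big)$ are discs. As $\mu\to0$,
\[
D_{\varphi_\mu}\Psi=D_\varphi\Psi+2\re\big(\mu\Lambda(V)\big)+o(|\mu|),\qquad d(\varphi_\mu,\varphi)\le|\mu|\max_{\oDe}|V|+o(|\mu|),
\]
where $|V|$ is the length of the real vector $V+\overline V$. So \eqref{eke} implies $|\Lambda(V)|\le\var\max_{\oDe}|V|$.

Let $q$ be a smooth strictly plurisubharmonic function on $Y$. For large $N$ the Hermitian metric $e^{Nq}|\cdot|^2$ on $T^{10}Y$ has negative Griffiths curvature at the points of the compact set $L$. Then $e^{Nq\circ\varphi}|V|^2$ is subharmonic, whence $\max_{\oDe}|V|\le C\max_{\partial\Delta}|V|$ and
\[
|\Lambda(V)|\le C\var\max_{\partial\Delta}|V|.
\]
By the Hahn--Banach theorem $\Lambda$ is represented by a covector valued measure $\nu$ on $\partial\Delta$, whose total variation in the dual norm is at most $C\var$. The measure $\alpha\,d\sigma-d\nu$ then represents the functional $V\mapsto\alpha(0)(V(0))$. In particular, in our trivialization its components annihilate $\zeta,\zeta^2,\dots$. By the theorem of F. and M. Riesz it equals $\xi\,d\sigma$ with some $\xi\in H^1$. Testing on constant $V$ gives $\xi(0)=\alpha(0)$. Since $(\alpha-\xi)\,d\sigma=d\nu$, \eqref{stat} follows.
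\end{proof}

\begin{proof}[Proof of Theorem 3.1]
With $\varphi,\xi,\alpha$ as in the lemma, let $F=Q(\xi)$ and $G=Q(\alpha)$. In our trivialization the coefficients of $Q$ are bounded holomorphic functions on $\Delta$, so $F\in H^{1/2}$. Further, $F(0)=G(0)$. Put $\delta=|\xi-\alpha|$. Since $L$ is compact, there is a constant $C_1\ge1$, independent of $\var$, such that
\[
|G|\le C_1\quad\text{on }\oDe,\qquad|F-G|\le C_1(\delta+\delta^2)\quad\text{a.e. on }\partial\Delta.
\]

The function $F$ need not be integrable on $\partial\Delta$, so in place of the mean value property we use Jensen's inequality. Let $0<\kappa\le1/(2C_1)$. Then $|1+\kappa G|\ge1/2$, and a.e. on $\partial\Delta$
\[
\log|1+\kappa F|\le\log|1+\kappa G|+\log(1+\delta+\delta^2)\le\log|1+\kappa G|+2\delta.
\]
Jensen's inequality for $1+\kappa F\in H^{1/2}$ and \eqref{stat} give
\[
\log|1+\kappa G(0)|\le\int_{\partial\Delta}\log|1+\kappa G|\,d\sigma+2C\var.
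\]
As $\big|\log|1+z|-\re z\big|\le|z|^2$ for $|z|\le1/2$, we conclude
\[
D_\varphi\re Q(\partial\Psi)=\int_{\partial\Delta}\re G\,d\sigma-\re G(0)\ge-2C\var/\kappa-2C_1^2\kappa.
\]
It remains to take $\kappa=\sqrt\var$ and let $\var\to0$ along a sequence.
\end{proof}

\section{Discs in Grauert tubes}

We return to a Grauert tube $T^rM$ over a complete $M$. Fix $s\in(0,r)$ and let
\[
\gamma=\frac1{\cos^2(\pi s/2r)}.
\]

\begin{prop}
Let $\rho:M\to[0,\infty)$ be smooth and compactly supported, with $|d\rho|\le1$. Then for any disc $\psi$ in $T^sM$ and any $\lambda_0>0$
\[
D_\psi(\lambda_0E+\rho)\ge-\gamma/\lambda_0.
\]
\end{prop}

For very large $\lambda_0$ this is clear, since then $\lambda_0E+\rho$ is plurisubharmonic on $T^sM$. How large depends on the geometry over $\supp\rho$. We will use Theorem 3.1 to control the loss as the coefficient of $E$ is lowered, and the loss will not depend on that geometry.

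\begin{proof}
To satisfy the assumptions of Theorem 3.1 we modify $E$ near the boundary of $T^sM$. Choose $0<t_1<t_2<t_3<s^2/2$ so that $E\circ\psi\le t_1$, and a smooth $\beta:\bR\to[0,1]$ that is $0$ on $(-\infty,t_2]$ and $1$ on $[t_3,\infty)$. The set $\{v:|v|\le s,\ pv\in\supp\rho\}$ is compact in $T^rM$. Hence there is an $N>0$ such that on $T^sM$
\begin{equation}\label{N}
i\partial\overline\partial\rho\ge-Ni\partial\overline\partial E,\qquad i\partial\overline\partial\big(\beta(E)\rho\big)\ge-Ni\partial\overline\partial E.
\end{equation}
Next choose a smooth $\chi:\bR\to\bR$ with
\[
\chi(t)=t\ \text{ for }t\le t_1,\qquad\chi'''\ge0,\qquad\chi'(t_2)\ge N/\lambda_0.
\]
Then $\chi''\ge0$ and $\chi'\ge1$. For $\lambda\ge\lambda_0$ put
\[
\Psi_\lambda=\lambda\chi(E)+\rho,\qquad m(\lambda)=\inf\{D_\varphi\Psi_\lambda:\varphi\text{ is a disc in }T^sM\}.
\]

The function $w=\lambda\chi(E)+\beta(E)\rho$ is plurisubharmonic on $T^sM$: where $E<t_2$ the second term vanishes, and where $E\ge t_2$ we have $\lambda\chi'(E)\ge N$ and \eqref{N} applies. Because $\rho\ge0$, we have $w\le\Psi_\lambda$, with equality outside the compact set $\{v:E(v)\le t_3,\ pv\in\supp\rho\}$. So Theorem 3.1 applies with $Y=T^sM$, $\Psi=\Psi_\lambda$, and $Q$ from Theorem 2.2. Let $\varphi_k$ be the discs it provides.

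By \eqref{Q1}
\[
\re Q(\partial\Psi_\lambda)=-2\lambda^2E\chi'(E)^2+\re Q(\partial\rho),
\]
and by \eqref{Q2} $|Q(\partial\rho)|\le\gamma$ on $T^sM$. Thus $D_{\varphi_k}\re Q(\partial\rho)\le2\gamma$, and
\[
\limsup_{k\to\infty}D_{\varphi_k}\big(E\chi'(E)^2\big)\le\gamma/\lambda^2.
\]
The derivative of $t\chi'(t)^2-\chi(t)$ is $\chi'(\chi'-1)+2t\chi'\chi''$, which is nonnegative and nondecreasing for $t\ge0$. Therefore $E\chi'(E)^2-\chi(E)$ is plurisubharmonic, and
\[
\limsup_{k\to\infty}D_{\varphi_k}\chi(E)\le\gamma/\lambda^2.
\]
If $\mu>\lambda$, then $m(\mu)\le D_{\varphi_k}\Psi_\lambda+(\mu-\lambda)D_{\varphi_k}\chi(E)$. In the limit
\begin{equation}\label{step}
m(\mu)-m(\lambda)\le(\mu-\lambda)\gamma/\lambda^2,\qquad\mu>\lambda\ge\lambda_0.
\end{equation}

Now take $\lambda_1>\max(N,\lambda_0)$. By \eqref{N} $\Psi_{\lambda_1}$ is plurisubharmonic, so $m(\lambda_1)=0$. Adding up \eqref{step} over finer and finer partitions of $[\lambda_0,\lambda_1]$ we find
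\[
-m(\lambda_0)\le\int_{\lambda_0}^{\lambda_1}\frac{\gamma\,d\lambda}{\lambda^2}\le\frac\gamma{\lambda_0}.
\]
Since $\Psi_{\lambda_0}=\lambda_0E+\rho$ on the image of $\psi$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem 1.3]
Optimizing over $\lambda_0$ in Proposition 4.1 gives
\begin{equation}\label{opt}
-D_\varphi\rho\le2\sqrt{\gamma D_\varphi E}.
\end{equation}
Let $o=p\varphi(0)$, and choose $R$ so that $p\varphi(\oDe)$ lies in the ball of radius $R$ about $o$. The function $\rho_0=\max\big(0,R-\dist(\cdot,o)\big)$ has Lipschitz constant at most $1$, and it is compactly supported because $M$ is complete. Mollifying in charts, patching, and multiplying by constants close to $1$, we can approximate it uniformly by functions $\rho$ as in Proposition 4.1. Hence \eqref{opt} holds for $\rho_0$, and $-D_\varphi\rho_0$ is the left side of \eqref{main}.
\end{proof}

\section{Holomorphic convexity}

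We keep the tube $X=T^rM$ over a complete $M$, and for $0<s<r$ set
\[
\ell(s)=\frac{\sqrt2\,s}{\cos(\pi s/2r)}.
\]
For a disc $\varphi$ in $T^sM$ we have $D_\varphi E\le s^2/2$, so by Theorem 1.3
\begin{equation}\label{ell}
\int_{\partial\Delta}\dist\big(p\varphi(\zeta),p\varphi(0)\big)\,d\sigma(\zeta)\le\ell(s).
\end{equation}

\begin{thm}
If $\rho:M\to\bR$ has Lipschitz constant at most $1$ and $0<s<r$, then there is a plurisubharmonic function $w$ on $T^sM$ such that $\rho-\ell(s)\le w\le\rho$.
\end{thm}

\begin{proof}
By \eqref{ell}, $D_\varphi\rho\ge-\ell(s)$ for all discs in $T^sM$. So the envelope $w=P_{T^sM}\,\rho$ will do.
\end{proof}

To pass to Theorem 1.2 we recall three facts.

(i) A complex manifold is Stein if it has a real valued, upper semicontinuous, strictly plurisubharmonic function with relatively compact sublevel sets. In this form, without continuity, the result is due to Forn\ae ss--Narasimhan \cite[Theorem 6.1]{FN}.

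(ii) If $K$ is a compact subset of a Stein manifold $Y$, then a plurisubharmonic function on $Y$ is bounded above on the holomorphic hull $\widehat K$ by its maximum on $K$. A Stein open set $\Omega\subset Y$ that contains the hulls of all its compact subsets is Runge in $Y$, and hulls taken in $\Omega$ and in $Y$ agree. See \cite{H,FN}.

(iii) The union of an increasing sequence of Stein open sets, each Runge in the next, is Stein \cite{St}.

\begin{proof}[Proof of Theorem 1.2]
Let $s<r$ and $o\in M$, and apply Theorem 5.1 with $\rho=\dist(\cdot,o)$. The function
\[
w(v)+\frac1{s^2-|v|^2},\qquad v\in T^sM,
\]
is real valued and strictly plurisubharmonic. Since $w\ge\rho-\ell(s)$ and $M$ is complete, its sublevel sets are relatively compact in $T^sM$. By (i), $T^sM$ is Stein. If $s<s'<r$, then (ii), applied to the function $E$ on $T^{s'}M$, shows that $T^sM$ is Runge in $T^{s'}M$. By (iii), $T^rM$ is Stein.
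\end{proof}

It now follows from (ii) that each $T^sM$ is Runge in $X$. So it does not matter in which of these manifolds the hull of a compact $K\subset T^sM$ is computed.

\begin{cor}
Let $0<s<r$.

(a) If $K\subset\{v\in X:|v|\le s\}$ is compact, then
\[
\widehat K\subset\{v\in X:|v|\le s,\ \dist(pv,pK)\le\ell(s)\}.
\]

(b) $T^sM$ is hyperconvex: it has a bounded plurisubharmonic function $w<0$ such that the sets $\{w<c\}$, $c<0$, are relatively compact.
\end{cor}

\begin{proof}
(a) For $s'\in(s,r)$ apply (ii) on $T^{s'}M$ to $E$, and to the function that Theorem 5.1 associates with $\rho=\dist(\cdot,pK)$. Then let $s'\to s$.

(b) Let $U\subset T^{s/2}M$ be nonempty, open and relatively compact, and let $w$ be the envelope on $T^sM$ of the function that is $-1$ on $U$ and $0$ elsewhere. Then $-1\le w\le0$, and $w<0$ by the maximum principle. We have $w(v)\ge2(|v|^2/s^2-1)$, since the right side is a plurisubharmonic minorant. By \eqref{ell} and Chebyshev's inequality, also $w(v)\ge-\ell(s)/\dist(pv,pU)$ wherever the denominator is positive. These two bounds imply (b).
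\end{proof}

\section{Approximation}

The bound $\ell(s)$ is of order $s$ as $s\to0$. By iterating it we can control hulls of sets that contain arbitrarily large pieces of $M$.

\begin{prop}
Let $0<s<r$, and let $K\subset\{v\in X:|v|\le s\}$ and $L\subset M$ be nonempty compact sets. If $v$ is in the hull of $K\cup L$ and $\dist(pv,pK)\ge8\ell(s)$, then $v\in M$.
\end{prop}

\begin{proof}
Write $Z$ for the hull and $\rho=\dist(\cdot,pK)$. We claim that for $R\ge0$ and $0<t\le s$
\begin{equation}\label{halve}
|v|\le t\ \text{ on }Z\cap\{\rho\ge R\}\quad\text{implies}\quad|v|\le t/2\ \text{ on }Z\cap\{\rho\ge R+4\ell(t)\}.
\end{equation}
Let $K'=Z\cap\{\rho=R\}$. By Rossi's local maximum modulus principle \cite{Ro}, $Z\cap\{\rho>R\}$ is contained in the hull of $K'\cup L$. With $\var>0$ and $t'\in(t,r)$ define
\[
u(v)=\begin{cases}|v|^2-t^2&\text{if }\rho(v)<R+\var,\\|v|^2&\text{otherwise,}\end{cases}
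\]
and let $w$ be the envelope of $u$ on $T^{t'}M$. Then $w\le0$ on $K'\cup L$, hence on $Z\cap\{\rho>R\}$. On the other hand, by the plurisubharmonicity of $|v|^2$, \eqref{ell}, and Chebyshev's inequality,
\[
w(v)\ge|v|^2-\frac{t^2\ell(t')}{\rho(v)-R-\var}\qquad\text{if }\rho(v)>R+\var.
\]
Letting $\var\to0$ and $t'\to t$ we obtain \eqref{halve}.

Now $|v|\le s$ on $Z$. Apply \eqref{halve} with $t=s,s/2,s/4,\dots$, starting from $R=0$. Since $\sum_{k\ge0}4\ell(2^{-k}s)\le8\ell(s)$, we find $v=0$ on $Z\cap\{\rho\ge8\ell(s)\}$.
\end{proof}

\begin{thm}
Let $X=T^rM$ be a Grauert tube over a complete $M$. Given continuous functions $g:M\to\bC$ and $\var:M\to(0,\infty)$, there is a holomorphic function $F$ on $X$ such that $|F-g|<\var$ on $M$.
\end{thm}

\begin{proof}
Manne--Wold--\O vrelid \cite{MWO} prove that such approximation is possible on any closed, smooth, totally real submanifold $M$ of a Stein manifold $X$ that is holomorphically convex and has bounded exhaustion hulls. The first condition means that hulls of compact subsets $L\subset M$ lie in $M$. The second means that for each compact $K\subset X$ the sets $\widehat{K\cup L}\setminus M$ lie in a compact set independent of $L$. Our $X$ is Stein by Theorem 1.2. The first condition holds because $M=\{E=0\}$, and the second by Proposition 6.1.
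\end{proof}

For $M=\bR$ and $r=\infty$ this is Carleman's classical theorem.

\section{Examples}

We close with three examples that concern the scope of Theorems 1.2 and 1.3.

\begin{example}
A complete manifold that has a Grauert tube may have unbounded curvature. Let $H=\{x+iy:y>0\}$ be the hyperbolic plane of curvature $-1$. The adapted structure of $H$, and so of $H\times\bR^2$, exists on the tube of radius $\pi/2$. The group $\bR$ acts freely, properly, and isometrically on $H\times\bR^2$, by translating $x$ and simultaneously rotating $\bR^2$. The quotient $M$ is complete, and by Aguilar's construction \cite{A} K\"ahler reduction gives an adapted structure on $T^{\pi/2}M$. With polar coordinates $\varrho,\theta$ on $\bR^2$ the metric of $M$ is
\[
\frac{dy^2}{y^2}+d\varrho^2+\frac{\varrho^2\,d\theta^2}{1+y^2\varrho^2}.
\]
Along the axis $\varrho=0$ the planes orthogonal to the axis have curvature $3y^2$.
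\end{example}

\begin{example}
Theorem 1.2 fails for incomplete manifolds, for which Definition 1.1 is read with geodesic segments. If $M=\bR^2\setminus\{0\}$ with the flat metric, then
\[
T^rM=\{z\in\bC^2:|\im z|<r,\ \re z\ne0\}.
\]
Holomorphic functions on this domain extend across the totally real plane $\re z=0$, so the domain is not Stein.
\end{example}

\begin{example}
The factor in \eqref{main} cannot be replaced by one that stays bounded as $s\to r$. Realize the hyperbolic plane as $M=\Delta$. Then $T^{\pi/2}M$ is the bidisc, with $M$ embedded as $\{(z,\overline z)\}$, see \cite{BHH}, and $p(z,\overline w)$ is the hyperbolic midpoint of $z$ and $w$. For the discs $\varphi(\zeta)=(c\zeta,0)$, $0<c<1$, the left side of \eqref{main} is $\operatorname{artanh}c$. This tends to $\infty$ as $c\to1$, while $D_\varphi E\le\pi^2/8$.
\end{example}

\begin{thebibliography}{MWO}

\bibitem[A]{A} R. Aguilar, Symplectic reduction and the homogeneous complex Monge--Amp\`ere equation, Ann. Global Anal. Geom. 19 (2001), 327--353.

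\bibitem[AB]{AB} R. Aguilar, D. Burns, On the algebraicization of certain Stein manifolds, arXiv:math/0010287.

\bibitem[BHH]{BHH} D. Burns, S. Halverscheid, R. Hind, The geometry of Grauert tubes and complexification of symmetric spaces, Duke Math. J. 118 (2003), 465--491.

\bibitem[E]{E} I. Ekeland, On the variational principle, J. Math. Anal. Appl. 47 (1974), 324--353.

\bibitem[FN]{FN} J. E. Forn\ae ss, R. Narasimhan, The Levi problem on complex spaces with singularities, Math. Ann. 248 (1980), 47--72.

\bibitem[F]{F} F. Forstneri\v c, Manifolds of holomorphic mappings from strongly pseudoconvex domains, Asian J. Math. 11 (2007), 113--126.

\bibitem[G]{G} H. Grauert, On Levi's problem and the imbedding of real-analytic manifolds, Ann. of Math. 68 (1958), 460--472.

\bibitem[GS]{GS} V. Guillemin, M. Stenzel, Grauert tubes and the homogeneous Monge--Amp\`ere equation I, II, J. Differential Geom. 34 (1991), 561--570, and 35 (1992), 627--641.

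\bibitem[HI]{HI} S. Halverscheid, A. Iannuzzi, Maximal complexifications of certain homogeneous Riemannian manifolds, Trans. Amer. Math. Soc. 355 (2003), 4581--4594.

\bibitem[H]{H} L. H\"ormander, An introduction to complex analysis in several variables, 3rd ed., North-Holland, 1990.

\bibitem[K1]{K1} S.-J. Kan, Complete hyperbolic Stein manifolds with prescribed automorphism groups, Comment. Math. Helv. 82 (2007), 371--383; arXiv:math/0412420.

\bibitem[K2]{K2} S.-J. Kan, Constructing strictly plurisubharmonic functions on the complexification of certain non-compact manifolds, arXiv:1108.5846.

\bibitem[L1]{L1} L. Lempert, La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule, Bull. Soc. Math. France 109 (1981), 427--474.

\bibitem[L2]{L2} L. Lempert, Adapted complex and involutive structures, arXiv preprint, 2019.

\bibitem[LSz]{LSz} L. Lempert, R. Sz\H{o}ke, Global solutions of the homogeneous complex Monge--Amp\`ere equation and complex structures on the tangent bundle of Riemannian manifolds, Math. Ann. 290 (1991), 689--712.

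\bibitem[MWO]{MWO} P. E. Manne, E. F. Wold, N. \O vrelid, Holomorphic convexity and Carleman approximation by entire functions on Stein manifolds, Math. Ann. 351 (2011), 571--585.

\bibitem[P1]{P1} E. A. Poletsky, The Euler--Lagrange equations for extremal holomorphic mappings of the unit disk, Michigan Math. J. 30 (1983), 317--333.

\bibitem[P2]{P2} E. A. Poletsky, Plurisubharmonic functions as solutions of variational problems, Proc. Sympos. Pure Math. 52, Part 1, Amer. Math. Soc., 1991, 163--171.

\bibitem[R]{R} J.-P. Rosay, Poletsky theory of disks on holomorphic manifolds, Indiana Univ. Math. J. 52 (2003), 157--169.

\bibitem[Ro]{Ro} H. Rossi, The local maximum modulus principle, Ann. of Math. 72 (1960), 1--11.

\bibitem[So]{So} K. Song, Revised Demailly's affineness criterion and algebraization of entire Grauert tubes, arXiv:2605.05582.

\bibitem[St]{St} K. Stein, \"Uberlagerungen holomorph-vollst\"andiger komplexer R\"aume, Arch. Math. 7 (1956), 354--361.

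\bibitem[Sz]{Sz} R. Sz\H{o}ke, Complex structures on tangent bundles of Riemannian manifolds, Math. Ann. 291 (1991), 409--428.

\end{thebibliography}

\end{document}
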